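\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb E}
\newcommand\sq{\mathfrak s}
\newcommand\sym{\mathrm{sym}^2}
\renewcommand{\Re}{\textnormal{Re}}
\renewcommand{\Im}{\textnormal{Im}}

\begin{document}

\title{The Number of Real Zeroes of Half-integral Weight Hecke Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a typical Hecke cusp form in the Kohnen plus space with weight of size $K$ has $\asymp\sqrt K\log K$ real zeroes above height $Y$, for $K^\vartheta\le Y\le K^{1/2-\vartheta}$. This is the order of magnitude predicted by the model of Ghosh and Sarnak. We also disprove the conjecture that almost all zeroes of these forms high in the cusp are real: at most half of them are. The main tool is a large sieve inequality for products of two Fourier coefficients, proved by counting close pairs of closed geodesics.
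\end{abstract}

\maketitle

\section{Introduction and the main results}

\noindent By the work of Rudnick \cite{Ru} and Holowinsky--Soundararajan \cite{HS}, the zeroes of a Hecke cusp form of large weight $k$ equidistribute on the modular surface. Ghosh and Sarnak \cite{GS} asked how many of them lie on the lines
\[
\delta_1:=\{\Re(z)=-\tfrac12\}\qquad\text{and}\qquad\delta_2:=\{\Re(z)=0\},
\]
where the form is real-valued. Their random model makes two predictions about these real zeroes. Above height about $\sqrt{k\log k}$ almost every zero should be real. Below height $\sqrt k$ each line should carry $\sqrt k/2\pi$ zeroes per unit of hyperbolic length, and hence about $\frac1{4\pi}\sqrt k\log k$ zeroes in total. Nearly all real zeroes should therefore lie in the second range. The real zeroes found by Ghosh--Sarnak, Matom\"aki \cite{Ma} and Lester--Matom\"aki--Radziwi{\l\l} \cite{LMR} lie in the first, where a single Fourier coefficient dominates.

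J\"a\"asaari \cite{J1,J2} took up the problem in half-integral weight, where the coefficients are not multiplicative and equidistribution of zeroes was proved under GRH by Lester and Radziwi{\l\l} \cite{LR1}. Let $B^+_{k+1/2}$ be a Hecke eigenbasis, with real Fourier coefficients, of the Kohnen plus space of cusp forms of weight $k+\frac12$ and level $4$. Put
\[
\mathcal S_K:=\bigcup_{K\le k\le 2K}B^+_{k+1/2},\qquad\text{so that}\quad\#\mathcal S_K\sim K^2/4.
\]
Let $Z(g,Y)$ be the number of zeroes of $g$, with multiplicity, in $\mathcal F_Y:=\{-\frac12\le\Re(z)<\frac12,\ \Im(z)\ge Y\}$. Let $Z_j(g,Y)$ be the number of these on $\delta_j$. The main theorem of \cite{J2} gives
\[
Z_j(g,Y)\gg K/Y\qquad\left(\sqrt{K\log K}\le Y\le K^{1-\vartheta}\right)
\]
for a positive proportion of $g\in\mathcal S_K$. At best this is a lower bound of size $\sqrt{K/\log K}$.

Our main result determines the order of magnitude in the second range.

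\begin{theorem}\label{main}
Fix $0<\vartheta<1/4$ and $\eps_0>0$. There are $c,C>0$ such that for large $K$ all but at most $\eps_0K^2$ of the forms $g\in\mathcal S_K$ satisfy, for $j\in\{1,2\}$,
\[
c\sqrt K\log K\le Z_j(g,Y)\le C\sqrt K\log K\qquad\text{for all }K^\vartheta\le Y\le K^{1/2-\vartheta},
\]
and also $Z_j(g,1)\le K^{1/2+\eps_0}$.
\end{theorem}

The principal assertion is the upper bound. For comparison, the valence formula gives $O(K)$, and $\mathcal F_Y$ is expected to contain $\asymp K/Y$ zeroes in all.

For the first range it is conjectured in \cite{J1} that, as in integral weight, almost all zeroes are real, with half of them on each line. This is false.

\begin{theorem}\label{half}
Fix $0<\vartheta<1/2$. All but $o(K^2)$ of the forms $g\in\mathcal S_K$ satisfy, uniformly for $\sqrt{K\log K}\le Y\le K^{1-\vartheta}$,
\[
Z(g,Y)\sim\frac k{4\pi Y}\qquad\text{and}\qquad Z_1(g,Y)+Z_2(g,Y)\le\left(\frac12+o(1)\right)Z(g,Y).
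\]
\end{theorem}

\begin{rem}
(1) We do not obtain the asymptotic formula suggested by the model. For bounded $Y$ our upper bound exceeds the predicted order by $K^{o(1)}$.

(2) Theorem \ref{half} reflects the plus space condition: the exponents in the Fourier expansion have gaps alternately $1$ and $3$. Heuristically a gap of length $3$ produces three equally spaced zeroes on a horocycle, only one of which is real. So the constant $\frac12$ should be sharp, with the other zeroes near $\Re(z)=\pm\frac16,\pm\frac13$. We do not prove this.
\end{rem}

\section{The Strategy}

\noindent Let $f$ be the Shimura lift of $g$. It has weight $2k$ and normalised Hecke eigenvalues $\lambda_f(m)$. Write
\[
g(z)=\sum_{n\ge1}c_g(n)n^{k/2-1/4}e(nz).
\]
Only \emph{admissible} $n$ occur, meaning $(-1)^kn\equiv0,1\pmod4$. By Waldspurger's formula we may scale $g$ so that
\begin{equation}\label{norm}
c_g(|d|)^2=L(\tfrac12,f\otimes\chi_d)
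\end{equation}
for all fundamental discriminants $d$ with $(-1)^kd>0$. Sums over $d$ always run over these. With the harmonic weights $\omega_f:=2\pi^2/((2k-1)L(1,\sym f))$, put
\[
\E[F]:=\frac1K\sum_{g\in\mathcal S_K}\omega_fF(g),\qquad \E_N[F]:=\frac1N\int_N^{2N}\E[F(g,x)]\,\mathrm dx.
\]

At height about $K/N$ the value of $g$ is a sum of about $H=N/\sqrt K$ consecutive Fourier terms, and $g$ oscillates on the hyperbolic scale $K^{-1/2}$. As in the work of Donnelly and Fefferman \cite{DF}, we control zeroes by growth. If $g$ attains its typical size within distance $LK^{-1/2}$ of a point of $\delta_j$, then Jensen's formula allows only $O(L^2)$ zeroes on a segment of that length. So it suffices to show that this fails with probability decaying faster than $1/L$.

The mass of $g$ in such a small region is a quadratic form in the $c_g(n)$. Its variance involves four different coefficients, which Waldspurger's formula does not reach. The next proposition handles the off-diagonal part.

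\begin{prop}\label{sieve}
Let $1\le N\le K$ and $1\le T\le M$. Let $|a_x(m,n)|\le1$ be independent of $g$ and $k$, measurable in $x$, and supported on
\[
m,n\in[N/2,4N],\qquad|n-x|\le M,\qquad0<|m-n|\le T.
\]
Then
\[
\E_N\Big[\Big|\sum_{m,n}a_x(m,n)c_g(m)c_g(n)\Big|^2\Big]\ll MT\left(1+K^\eps\frac{M(\sqrt N+T)}N\right).
\]
\end{prop}

It is essential that the first term carries no factor $K^\eps$. The proof starts from Kohnen's formula \cite{Ko}, which expresses $c_g(m)c_g(n)$ through periods of $f$ over closed geodesics. We thicken the geodesics and apply Bessel's inequality to a test vector, in the spirit of Reznikov \cite{Re}. It remains to count close pairs of geodesics, as in the treatment of Linnik's basic lemma in \cite{ELMV}. For this we use a bound of Bir\'o \cite{Bi}.

The diagonal part is governed by
\[
\Lambda_g(x,M):=\frac1M\sum_{x<|d|\le x+M}c_g(|d|)^2.
\]

\begin{prop}\label{diag}
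There are numbers $\mathfrak m_g\asymp L(1,\sym f)$ and $\mathfrak e_g\ge0$, with $\mathfrak m_g>0$ and $\E[\mathfrak e_g^2]\ll K^{-1/5}$, such that the following holds. Fix $\sigma>0$. If $K^\sigma\le N\le K$ and $\max(1,N/(10\sqrt K))\le M\le N$, then
\[
\E_N\left[\max\big(|\Lambda_g(x,M)-\mathfrak m_g|-\mathfrak e_g,\,0\big)^2\right]\ll M^{-3/4}\log K.
\]
\end{prop}

The two propositions also bound the fourth moment of $g$ along $\delta_j$. The lower bound in Theorem \ref{main} then follows by comparing short averages of $g$ and $|g|$, a device applied to Fourier coefficients in \cite{LR2,J1,J2}.

\subsection{Organisation of the article}
Sections 3 and 4 contain notation and known results. Section 5 treats closed geodesics, and the two propositions are proved in Sections 6 and 7. We apply them to the local mass in Section 8 and prove the theorems in Sections 9 and 10.

\section{Notations}

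\noindent The letter $\eps$ denotes an arbitrarily small positive number that may change from line to line. Implied constants may depend on $\eps$ and on quantities declared fixed. We write $\tau(n)$ for the number of divisors of $n$, $\omega(n)$ for its number of distinct prime factors, and $\sq(n)$ for the largest integer whose square divides $n$. The Kronecker symbol of a discriminant $D$ is $\chi_D$, and $1$ counts as a fundamental discriminant. Distances and discs in the upper half-plane are hyperbolic.

\section{Preliminaries}

\subsection{Half-integral weight forms}
By \cite{KZ}, the normalisation (\ref{norm}) means $\langle g,g\rangle=\pi^k\langle f,f\rangle/\Gamma(k)$, where $\langle g,g\rangle$ includes the factor $1/6$. Every admissible $n$ is uniquely $|d|r^2$, and
\begin{equation}\label{squares}
c_g(|d|r^2)=c_g(|d|)\Psi_d(r),\qquad\Psi_d(r):=\sum_{t\mid r}\frac{\mu(t)\chi_d(t)}{\sqrt t}\lambda_f\left(\frac rt\right).
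\end{equation}
Deligne's bound gives $|\Psi_d(r)|\le\tau(r)^2$. With the convexity bound this gives $|c_g(n)|\le Kn$ for large $K$.

Suppose that $m$ is admissible and $D=|d|m$ is not a square. In our normalisation Kohnen's formula \cite[Theorem 3]{Ko} reads
\begin{equation}\label{kohnen}
c_g(|d|)c_g(m)=(-1)^{\lfloor k/2\rfloor}\frac{(2\pi)^k}{\Gamma(k)}D^{1/4-k/2}\sum_Q\chi_d(Q)\int_{C_Q}f(z)Q(z,1)^{k-1}\,\mathrm dz.
\end{equation}
Here $Q$ runs over the $\mathrm{SL}_2(\mathbb Z)$-classes of integral binary quadratic forms of discriminant $D$, $C_Q$ is the closed geodesic of $Q$, and $\chi_d(Q)\in\{0,\pm1\}$ is a genus character.

The Petersson formula for the plus space \cite[Proposition 4]{Ko} and the bound $|J_\nu(x)|\le(ex/2\nu)^\nu$ give
\begin{equation}\label{pet}
\sum_{g\in B^+_{k+1/2}}\omega_fc_g(m)c_g(n)\ll1_{m=n}+e^{-k}\qquad(m,n\le k/100).
\end{equation}

\subsection{Basic tools}
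The large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI} gives
\begin{equation}\label{LS}
\E\Big[\Big|\sum_{m\le X}a_m\lambda_f(m)\Big|^2\Big]\ll(KX)^\eps\left(1+\frac X{K^2}\right)\sum_m|a_m|^2.
\end{equation}
For $X\le K^{7/4}$ the factor $(KX)^\eps$ can be dropped. Indeed, insert a smooth majorant $h$ for the range of weights and apply the Petersson formula. By \cite[Corollary 8.2]{ILS} we have $\sum_k(-1)^kh(\frac{2k-1}K)J_{2k-1}(t)\ll tK^{-4}$ for $t\ll K^{7/4}$. By Weil's bound the off-diagonal terms then contribute $O(X^{2+\eps}K^{-5}\sum|a_m|^2)$.

Coefficients depending smoothly on the weight are handled by the inequality
\begin{equation}\label{sob}
\sup_{K/2\le s\le2K}|F(s)|^2\ll\frac1K\int_{K/2}^{2K}\left(|F(s)|^2+K^2|F'(s)|^2\right)\mathrm ds.
\end{equation}
The approximate functional equation (see \cite[Section 5]{J2}) is
\begin{equation}\label{afe}
c_g(|d|)^2=2\sum_{m\ge1}\frac{\lambda_f(m)\chi_d(m)}{\sqrt m}V_k\left(\frac m{|d|}\right),\qquad V_k(\xi):=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k+w)}{\Gamma(k)}\frac{e^{w^2}}{(2\pi\xi)^w}\frac{\mathrm dw}w.
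\end{equation}
For real $k\asymp K$ and $a,b\in\{0,1\}$, shifting the contour gives $(K\partial_k)^a(\xi\partial_\xi)^bV_k(\xi)\ll_A(1+\xi/K)^{-A}$. Hence (\ref{squares}), (\ref{LS}) and (\ref{sob}) imply
\begin{equation}\label{fourth}
\E[c_g(n)^4]\ll K^\eps\qquad(n\ll K).
\end{equation}
Finally, $\E[L(1,\sym f)^{\pm2}]\ll1$, see \cite{LW}. By Cauchy--Schwarz, any $\mathcal A\subset\mathcal S_K$ therefore satisfies
\begin{equation}\label{unweight}
\#\mathcal A\ll K^2\,\E[1_{\mathcal A}]^{1/2}.
\end{equation}
We call $\E[1_{\mathcal A}]$ the \emph{measure} of $\mathcal A$.

\section{Closed geodesics}

\noindent Let $\mathrm G=\mathrm{PSL}_2(\mathbb R)$, $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ and $a_u=\mathrm{diag}(e^{u/2},e^{-u/2})$. Let
\[
\varphi_f(\gamma):=f(\gamma i)j(\gamma,i)^{-2k}/\|f\|
\]
be the lift of $f$ to a unit vector in $L^2(\Gamma\backslash\mathrm G)$.

For a primitive form $Q$ of non-square discriminant $\Delta>0$, choose $\gamma_Q\in\mathrm G$ with $Q\circ\gamma_Q=\sqrt\Delta XY$. The orbit $u\mapsto\Gamma\gamma_Qa_u$ is closed. Let $\ell_Q$ be its length and $\mu_Q$ the measure $\mathrm du$ on it. The class number formula says that the lengths of the classes of discriminant $\Delta$ add up to $2\sqrt\Delta L(1,\chi_\Delta)$.

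Put $F=f|_{2k}\gamma_Q$. For $\gamma\in\mathrm G$ and $w=\gamma i$ we have
\[
\|f\|\int\varphi_f(x\gamma)\,\mathrm d\mu_Q(x)=j(\gamma,i)^{-2k}w^{-k}\int_w^{e^{\ell_Q}w}F(z)z^{k-1}\,\mathrm dz.
\]
The last integral is independent of $w$ by Cauchy's theorem. Therefore
\begin{equation}\label{shift}
\int\varphi_f(x\gamma)\,\mathrm d\mu_Q(x)=\left(\frac i{(ai+b)(ci+d)}\right)^k\mu_Q(\varphi_f)\qquad\text{for }\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation}
The same computation shows that the cycle integral of $Q$ in (\ref{kohnen}) is $\pm i^k\Delta^{(k-1)/2}\|f\|\mu_Q(\varphi_f)$, the sign depending only on the orientation.

\begin{lemma}\label{product}
Fix the parity of $k$. If $m,n$ are admissible and $mn$ is not a square, then
\[
\sqrt{\omega_f}\,c_g(m)c_g(n)=\rho_k\sum_{\Delta e^2=mn}\ \sum_{\mathrm{disc}\,Q=\Delta}b_{m,n}(Q)\mu_Q(\varphi_f).
\]
Here $Q$ runs over primitive classes, $|\rho_k|\asymp k^{-1/4}$, and $b_{m,n}(Q)\ll\Delta^{-1/4}e^\eps$ is independent of $g$ and $k$.
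\end{lemma}

\begin{proof}
Write $m=|d|r^2$ and $n=|d'|r'^2$. We claim that
\[
\Psi_d(r)\Psi_{d'}(r')=\sum_{t\mid rr'}\beta(t)\Psi_{d'}(rr'/t),\qquad|\beta(t)|\le10^{\omega(t)},
\]
with $\beta$ independent of $f$. It suffices to take $r=p^a$ and $r'=p^b$. By the Hecke relations the left side is a combination of the $\lambda_f(p^l)$, $l\le a+b$. Its leading coefficient is $1$, and all its coefficients have modulus at most $(1+p^{-1/2})^2$. Now substitute
\[
\lambda_f(p^l)=\sum_{i\le l}(\chi_{d'}(p)/\sqrt p)^{l-i}\Psi_{d'}(p^i).
\]
The claim follows since $(1+p^{-1/2})^2/(1-p^{-1/2})\le10$.

Thus $c_g(m)c_g(n)=\sum_t\beta(t)c_g(|d|)c_g(|d'|(rr'/t)^2)$. Apply (\ref{kohnen}) with discriminant $mn/t^2$. A primitive class of discriminant $\Delta=mn/e^2$ occurs only when $t\mid e$, so its total coefficient is at most $\sum_{t\mid e}10^{\omega(t)}(mn/t^2)^{-1/4}\ll\Delta^{-1/4}e^\eps$. As $\omega_f\|f\|^2=\Gamma(2k-1)(4\pi)^{1-2k}$, the remaining factor satisfies $|\rho_k|^2=\pi4^{1-k}\binom{2k-2}{k-1}\asymp k^{-1/2}$.
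\end{proof}

The codiscriminant of $Q=[A,B,C]$ and $Q'=[A',B',C']$ is $t=BB'-2AC'-2A'C$. We call a pair of primitive forms \emph{close} if $0<|t-\sqrt{\Delta\Delta'}|\le\sqrt{\Delta\Delta'}/K^2$.

\begin{lemma}\label{bessel}
Let $\mu=\sum_Qb(Q)\mu_Q$, a sum over primitive classes of non-square discriminant $O(K^2)$. Then
\[
K^{-3/2}\sum_{K\le k\le2K}\sum_f|\mu(\varphi_f)|^2\ll\sum_Q|b(Q)|^2\ell_Q+\log K\sum_{(Q,Q')}|b(Q)b(Q')|,
\]
where the last sum is over $\Gamma$-classes of close pairs.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the ball of radius $c/K$ about the identity in $\mathrm G$, with $c$ a small absolute constant. Define $\Phi\in L^2(\Gamma\backslash\mathrm G)$ by requiring, for test functions $v$,
\[
\int\Phi v=\frac1{\mathrm{vol}(\mathcal B)}\int_{\mathcal B}\int v(x\gamma)\,\mathrm d\mu(x)\,\mathrm d\gamma.
\]
Put $v_f(x)=\int_0^1\varphi_f(xa_u)\,\mathrm du$. These vectors lie in mutually orthogonal subrepresentations, and
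\[
\|v_f\|^2=\int_0^1\!\!\int_0^1\cosh\left(\frac{u-u'}2\right)^{-2k}\mathrm du\,\mathrm du'\ll K^{-1/2}.
\]
The measure $\mu$ is $a_u$-invariant. For $\gamma\in\mathcal B$ and $0\le u\le1$, the factor in (\ref{shift}) attached to $a_{-u}\gamma a_u$ is within $\frac12$ of $1$. Hence $|\int\Phi v_f|\ge\frac12|\mu(\varphi_f)|$, and Bessel's inequality gives
\[
\sum_{k,f}|\mu(\varphi_f)|^2\ll K^{-1/2}\|\Phi\|^2.
\]

Let $\mathcal T_Q=\gamma_Q\{a_u\}\mathcal B$. Then $|\Phi|\ll K^2\sum_Q|b(Q)|1_{\mathcal T_Q}$ on $\mathrm G$, where the sum is now over all forms in the given classes. Unfolding gives
\[
\|\Phi\|^2\ll K^4\sum_{(Q,Q')\bmod\Gamma}|b(Q)b(Q')|\,\mathrm{vol}\big(\Gamma_{Q,Q'}\backslash(\mathcal T_Q\cap\mathcal T_{Q'})\big),
\]
where $\Gamma_{Q,Q'}$ is the stabiliser of the pair. For $Q=Q'$ the volume is $O(K^{-2}\ell_Q)$.

Suppose that $Q\ne Q'$ and $\gamma\in\mathcal T_Q\cap\mathcal T_{Q'}$. Both $Q\circ\gamma/\sqrt\Delta$ and $Q'\circ\gamma/\sqrt{\Delta'}$ have the shape $[O(c/K),1+O(c^2/K^2),O(c/K)]$. Thus $t=\sqrt{\Delta\Delta'}(1+O(c^2/K^2))$. If $t^2=\Delta\Delta'$, the forms would share an irrational root and so be proportional. This is impossible, as they are primitive and distinct and $t>0$. So the pair is close.

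Write $Q'\circ\gamma_Q/\sqrt{\Delta'}=[A,t/\sqrt{\Delta\Delta'},C]$. Then $|4AC|\ge1/(\Delta\Delta')\gg K^{-4}$. The set $\gamma_Qa_u\mathcal B$ meets $\mathcal T_{Q'}$ only if $|A|e^u\le1$ and $|C|e^{-u}\le1$. This confines $u$ to an interval of length $O(\log K)$, so the volume is $O(K^{-2}\log K)$.
\end{proof}

Close pairs are counted by the following result.

\begin{lemma}[{\cite[Lemma 3.1]{Bi}}]\label{biro}
Let $\Delta,\Delta'$ be non-squares and $t^2\ne\Delta\Delta'$. The number of $\Gamma$-classes of pairs of forms with discriminants $\Delta,\Delta'$ and codiscriminant $t$ is
\[
\ll\tau(|t^2-\Delta\Delta'|)^2\,\sq\big(\gcd(\Delta,\Delta',t^2)\big).
\]
\end{lemma}

\section{Proof of Proposition \ref{sieve}}

\noindent We first record some mean values.

\begin{lemma}\label{means}
Summing over $m,n\le4N$ with $0<|m-n|\le T$, we have
\begin{enumerate}
\item $\sum\sq(mn)^{1/4}\ll NT$ and $\sum\sq(mn)^{1/2}\ll NT\log2N$;
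\item $\sum\sq(mn)/(m,n)\ll N^{1+\eps}(\sqrt N+T)$;
\item $\sum L(1,\chi_{mn})^2\ll NT$, where $mn$ is restricted to non-square discriminants.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m=lm_1$ and $n=ln_1$ with $l=(m,n)\le T$. Then $\sq(mn)=l\,\sq(m_1)\sq(n_1)$.

(1) Use $\sq(mn)^\beta\le l^\beta(\sq(m_1)^{2\beta}+\sq(n_1)^{2\beta})$. Each $n_1$ is paired with at most $2T/l$ values of $m_1$. Also $\sum_{n\le X}\sq(n)^{1/2}\ll X$ and $\sum_{n\le X}\sq(n)\ll X\log2X$. The remaining sum $\sum_ll^{\beta-2}$ converges.

(2) It suffices to show, for $X=4N/l$ and $U=T/l$, that
\[
\sum_{\substack{m_1,n_1\le X\\|m_1-n_1|\le U}}\sq(m_1)\sq(n_1)\ll X^{1+\eps}(\sqrt X+U).
\]
Bound $\sq(n)$ by $\sum_{ab^2=n}b$ and split $a\asymp A$, $b\asymp B$ dyadically. By Cauchy--Schwarz over intervals of length $U$, we may take $m_1$ and $n_1$ from the same dyadic piece. We must then count solutions of $|a/a'-(b'/b)^2|\ll U/(AB^2)$. The spacing lemma of Fouvry and Iwaniec \cite[Lemma 1]{FI} bounds the number of solutions with right side $\kappa$ by $O(AB\log2AB+\kappa A^2B^2)$. Multiply by $B^2$ and use $AB^2\le X$.

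(3) By \cite[Proposition 2.2]{GrS}, all but $X^{1/50}$ of the primitive characters of conductor at most $X$ satisfy $L(1,\chi)\ll|\prod_{p\le(\log X)^{100}}(1-\chi(p)/p)^{-1}|$. Take $X=16N^2$ and fix $h=m-n$.

If $\chi_{mn}$ is induced by a given $\chi_D$, then the squarefree part of $n$ divides $Dh$. This leaves $O(N^{1/2+\eps})$ values of $n$, so the exceptional characters contribute $O(N)$. For the others, Mertens' theorem gives
\[
L(1,\chi_{mn})\ll\prod_{2<p\le\frac12\log N}\left(1+\frac1p\left(\frac{n(n+h)}p\right)\right).
\]
The right side is periodic in $n$ with period $O(N)$. The Legendre symbol has mean $-1/p$ when $p\nmid h$, so the mean square of the product is $\ll\prod_{p\mid h}(1+1/p)^2$. This is bounded on average over $h$.
\end{proof}

We now prove the proposition. Treat each parity of $k$ separately and keep only admissible pairs. For fixed $x$ let $\mathcal P_x$ be the set of pairs in the support, and put
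\[
A(D):=\#\{(m,n)\in\mathcal P_x:mn=D\},\qquad\Sigma_x:=\sum_{(m,n)\in\mathcal P_x}\sq(mn)^{1/2}.
\]
There are $O(\Sigma_x/\sqrt N)$ pairs with $mn$ a square. By (\ref{fourth}) they contribute $O(K^\eps\Sigma_x^2/N)$ to the mean square over $g$. To the other pairs we apply Lemmas \ref{product} and \ref{bessel}, noting that $|\rho_k|^2/K\asymp K^{-3/2}$.

\emph{Close pairs.} Since $N\le K$, there are $O(1)$ values of $t$ for given $\Delta,\Delta'$. By Lemma \ref{biro} there are then $\ll K^\eps\sq(\Delta)^{1/2}\sq(\Delta')^{1/2}$ classes of close pairs. If $D=\Delta e^2$, then $\Delta^{-1/4}\sq(\Delta)^{1/2}=D^{-1/4}\sq(D)^{1/2}$. So the close pairs also contribute $O(K^\eps\Sigma_x^2/N)$.

Because $T\le M$, we have $\sum_{\mathcal P_x}(m,n)\ll K^\eps MT$. A given pair lies in $\mathcal P_x$ for a set of $x$ of measure at most $2M$. Hence Cauchy--Schwarz and Lemma \ref{means}(2) give
\[
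\frac1N\int_N^{2N}\frac{\Sigma_x^2}N\,\mathrm dx\ll K^\eps MT\cdot\frac{M(\sqrt N+T)}N.
\]

\emph{Equal geodesics.} By the class number formula these contribute
\[
\ll\sum_\Delta L(1,\chi_\Delta)\Big(\sum_ee^\eps A(\Delta e^2)\Big)^2.
\]
The $D$ that occur satisfy $D\asymp N^2$ and $\sqrt D=x+O(M)$. So if $e$ occurs in the inner sum, that sum has $O(1+eM/N)$ non-zero terms. Also $L(1,\chi_\Delta)\ll e^\eps L(1,\chi_D)$ and $e\mid\sq(D)\le4N$. By Cauchy--Schwarz the contribution is
\[
\ll\sum_DA(D)^2\left(\sq(D)^{1/8}L(1,\chi_D)+K^\eps\sq(D)^{1/2}\frac M{\sqrt N}\right).
\]
If $T\le\sqrt N$, the identity $4mn=(m+n)^2-(m-n)^2$ shows that $A(D)\le2$. Otherwise $A(D)\ll K^\eps$ and $M>\sqrt N$. In either case Cauchy--Schwarz and parts (1) and (3) of Lemma \ref{means} bound the average over $x$ by $O(MT(1+K^\eps M/\sqrt N))$. This completes the proof. \qed

\section{Proof of Proposition \ref{diag}}

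\noindent Fix the parity of $k$. The mean of $\chi_d(m)$ over $d$, per unit length, is
\[
\varrho(m):=1_{m=\square}\cdot\frac3{\pi^2}\prod_{p\mid m}\frac p{p+1}.
\]
Put $E_m(x,U):=\sum_{x<|d|\le x+U}\chi_d(m)-\varrho(m)U$.

\begin{lemma}\label{chars}
For $N,M$ as in Proposition \ref{diag} and $0<U\le M$,
\[
\sum_{m\le K^3}\frac1m\cdot\frac1N\int_N^{2N}|E_m(x,U)|^2\,\mathrm dx\ll M^{5/4}\log K.
\]
\end{lemma}

\begin{proof}
Write $m=m_0m_1^2$ with $m_0$ squarefree, and $d=d_0d_1$ with $d_0\in\{1,-4,\pm8\}$ and $d_1$ odd. For fixed $d_0$, the number $n=|d_1|$ runs over the squarefree integers in one odd class modulo $4$, and $\chi_d(m)=\chi_{d_0}(m)(\frac mn)$. Define $\beta$ by
\[
\sum_b\beta(b)b^{-w}=\prod_{p\mid2m_1}(1-p^{-w})\prod_{p\nmid2m_1}(1-p^{-2w}),
\]
so that $1*\beta$ detects the squarefree integers coprime to $2m_1$. Then $E_m(x,U)$ is a bounded linear combination of eight sums
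\begin{equation}\label{decomp}
\sum_b\beta(b)\psi(b)D_\psi\left(\frac x{b|d_0|},\frac U{b|d_0|}\right),\qquad D_\psi(x,U):=\sum_{x<n\le x+U}\psi(n)-U1_{\psi=1}.
\end{equation}
Here $\psi$ is the primitive character of $\mathbb Q(\sqrt{\pm m_0})$, of conductor $q_\psi\asymp m_0$.

First consider $b>M^4$. Write $b=b_1e^2$ with $b_1\mid2m_1$. For fixed $b_1$, Cauchy--Schwarz over the integers in the interval bounds the mean square of these terms by
\[
\ll M^2\sum_{e,e'>M^2/\sqrt{b_1}}\frac1{b_1[e,e']^2}\ll\frac{M^2}{b_1}\left(\frac{M^2}{\sqrt{b_1}}\right)^{-1/2}\le M.
\]
The terms coming from $U1_{\psi=1}$ are smaller. So $b>M^4$ contributes $\ll M\sum_m\tau(m_1)^2/m\ll M\log K$.

Now let $b\le M^4$ and $N'=N/(b|d_0|)$. By Parseval's identity and the evaluation of Gauss sums, the mean square of $D_\psi(\cdot,U)$ over a period is at most $U$. So if $q_\psi\ll N'$, the $b$th term of (\ref{decomp}) has mean square $O(M/b)$. Also $\sum_{b\le M^4}|\beta(b)|b^{-1/2}\ll\tau(m_1)\log2M$. By Minkowski's inequality, the terms with $q_\psi\ll N'$ contribute $O(M(\log2M)^2\log K)$.

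Suppose that $M>N^{1/40}$. For $X\gg N'$, Heath-Brown's large sieve \cite[Corollary 2]{HB} gives
\[
\frac1X\sum_{q_\psi\le X}\Big|\sum_{n\in I}\psi(n)\Big|^2\ll K^\eps\,\#\{n_1,n_2\in I:n_1n_2=\square\}
\]
for our intervals $I\subset[N',3N']$. There are $O(N'K^\eps)$ such pairs up to $3N'$, so the right side has mean $O(K^\eps M/b)$ over $x$. As before, the terms with $q_\psi>N'$ contribute $O(K^\eps M)=O(M^{5/4})$.

Suppose instead that $M\le N^{1/40}$. If $m\le N^{7/8}$, then always $q_\psi\ll N'$. For $m>N^{7/8}$ we return to the definition of $E_m$. The terms $\varrho(m)U$ contribute $O(M^2N^{-7/16})$. On opening the square of the character sum, the terms $d=d'$ give $O(M\log K)$. For $d\ne d'$, Burgess's bound \cite{Bu} gives $\sum_{m\le y}\chi_d\chi_{d'}(m)\ll y^{1/2}N^{3/8+\eps}$. So these terms give $O(M^2N^{-1/16+\eps})=O(M)$.
\end{proof}

To prove the proposition, put $\mathfrak m_g(u):=2\sum_m\lambda_f(m)\varrho(m)m^{-1/2}V_k(m/u)$. By (\ref{afe}),
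\[
\Lambda_g(x,M)-\frac1M\int_x^{x+M}\mathfrak m_g(u)\,\mathrm du=\frac2M\sum_m\frac{\lambda_f(m)}{\sqrt m}\int_0^MV_k\left(\frac m{x+U}\right)\mathrm d_UE_m(x,U).
\]
Truncate at $m\le K^{1+\eps}N$ and integrate by parts. Then apply (\ref{sob}), (\ref{LS}) and Lemma \ref{chars}. If $M\le N^{1/40}$, the hypothesis on $M$ forces $N\ll K^{20/39}$, so (\ref{LS}) holds without the factor $K^\eps$. If $M>N^{1/40}$, the proof of the lemma gave $O(K^\eps M)$, which leaves room for that factor. In both cases the difference above has $\E_N$-mean square $O(M^{-3/4}\log K)$.

It remains to evaluate $\mathfrak m_g(u)$. With $X_p(w)=(1-p^{-2w})L_p(w,\sym f)$ we have
\[
\mathcal D(w):=\sum_r\frac{\lambda_f(r^2)\varrho(r^2)}{r^w}=\frac3{\pi^2}\prod_p\frac{pX_p(w)+1}{p+1}.
\]
Thus $\mathcal D(w)\ll|L(w,\sym f)|$ for $\Re(w)\ge3/4$, and $\mathfrak m_g:=2\mathcal D(1)$ is positive and $\asymp L(1,\sym f)$. Insert the definition of $V_k$ and move the contour to $\Re(w)=-1/8$. For $u\ge1$ and a suitable absolute $C$ this gives
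\[
|\mathfrak m_g(u)-\mathfrak m_g|\le\mathfrak e_g:=CK^{-1/8}\int_{\mathbb R}|L(\tfrac34+2it,\sym f)|e^{-t^2}\,\mathrm dt.
\]
The approximate functional equation of this $L$-value involves $\lambda_f(r^2)$ with $r\le K^{1+\eps}(1+|t|)^{O(1)}$. Hence (\ref{LS}) and (\ref{sob}) give $\E[\mathfrak e_g^2]\ll K^{-1/4+\eps}$. \qed

\section{The local mass}

\noindent Put $s=k-\frac12$ and parametrise heights by $y=s/(4\pi x)$. For $z=\alpha+iy$ let
\[
G(z)=G(\alpha,x):=\left(\frac{4\pi ey}s\right)^{s/2}g(z)=\sum_nc_g(n)e(n\alpha)W_s\left(\frac nx\right),\qquad W_s(t):=(te^{1-t})^{s/2}.
\]
Let $\sqrt K\le N\le K$ and $H=N/\sqrt K$. For $s\asymp K$ and $x\asymp N$ we have, with some $c>0$,
\begin{equation}\label{W}
W_s(n/x)+K|\partial_sW_s(n/x)|\ll e^{-c|n-x|/H},
\end{equation}
and $W_s(n/x)\gg1$ when $|n-x|\le H$.

Fix $\alpha_0\in\{-\frac12,0\}$ and a smooth probability density $\phi$ supported in $[-1,1]$. For $1\le L\le\sqrt K/10$, $L'\in\{0,L\}$ and $x\in[N,2N]$ define
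\[
\mathcal M_g(x;L,L'):=\frac1H\int_0^1\!\!\int_{-1}^1\left|G\left(\alpha_0+\frac{\beta L'}H,\,x+vHL\right)\right|^2\phi(\beta)\,\mathrm d\beta\,\mathrm dv.
\]

\begin{lemma}\label{mass}
Fix $0<\eta<1$. There is a set $\mathcal G_\eta\subset\mathcal S_K$, whose complement has measure $O(\eta)+o(1)$ with an absolute implied constant, such that for all $N,L,L'$ as above
\[
\E_N\left[1_{g\in\mathcal G_\eta}1_{\mathcal M_g(x;L,L')<\eta}\right]\ll_\eta\frac{\log K}{(HL)^{3/4}}+\frac1{1+L'}\left(\frac1L+K^\eps\sqrt{\frac NK}\right).
\]
\end{lemma}

\begin{proof}
Put $M=HL$ and $T=H/(1+L')$. Opening the square gives
\[
\mathcal M_g=\frac1M\sum_{m,n}c_g(m)c_g(n)e((m-n)\alpha_0)\widehat\phi\left(\frac{(n-m)L'}H\right)w(m,n),
\]
where $w(m,n)=H^{-1}\int_x^{x+M}W_s(m/u)W_s(n/u)\,\mathrm du$. The terms $m=n$ are non-negative, and their sum is at least $c_0\Lambda_g(x,M)$ for an absolute $c_0>0$.

Let $\mathcal O$ be the contribution of $m\ne n$. By (\ref{W}), terms outside $[N/2,4N]^2$ are negligible. Moreover the coefficient of $c_g(m)c_g(n)/M$, and $K$ times its $s$-derivative, are
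\[
\ll_A(1+|n-x|/M+|m-n|/T)^{-A}.
\]
Apply (\ref{sob}), split dyadically, and use Proposition \ref{sieve} with parameters $(2^iM,2^iT)$. Pieces with $2^iT<1$ are empty. Since $T\le H\le\sqrt N$, we obtain
\begin{equation}\label{off}
\E_N[|\mathcal O|^2]\ll\frac TM\left(1+K^\eps\frac M{\sqrt N}\right)=\frac1{1+L'}\left(\frac1L+K^\eps\sqrt{\frac NK}\right).
\end{equation}
Let $\mathcal G_\eta=\{g:\mathfrak m_g-\mathfrak e_g\ge4\eta/c_0\}$. Its complement has the stated measure because $\E[\mathfrak m_g^{-2}]\ll1$. If $g\in\mathcal G_\eta$ and $\mathcal M_g<\eta$, then $\Lambda_g(x,M)<2\eta/c_0$ or $|\mathcal O|>\eta$. Now apply Chebyshev's inequality with Proposition \ref{diag} and (\ref{off}).
\end{proof}

\begin{lemma}\label{L4}
Fix $\sigma>0$. If $K^{1/2+\sigma}\le N\le K^{3/4}$, then $\E_N[G(\alpha_0,x)^4]\ll H^2$.
\end{lemma}

\begin{proof}
The argument for (\ref{off}), with $M=T=H$, shows that the off-diagonal part of $G^2/H$ has mean square $O(1)$. For the diagonal part, by (\ref{W}) it suffices to bound the mean square of $H^{-1}\sum_{x<n\le x+H}c_g(n)^2$ over $g$ and $x\in[N/4,4N]$.

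Write $n=|d|r^2$. By (\ref{squares}) the terms with $r\le K^{\sigma/4}$ contribute at most
\[
\sum_r\tau(r)^4r^{-2}\Lambda_g(x/r^2,H/r^2).
\]
Each $\Lambda_g$ here has mean square $O(1)$ by Proposition \ref{diag}. The $n$ with $r>K^{\sigma/4}$ have density $O(K^{-\sigma/4})$. By Cauchy--Schwarz and (\ref{fourth}), their contribution has mean square $O(K^{\eps-\sigma/4})$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\noindent Let $\delta_j$ be the line $\Re(z)=\alpha_0$. We parametrise it by $t=\sqrt K\log x$ and write $z_t=\alpha_0+is/(4\pi x)$. Then $z_t$ and $z_{t'}$ are at distance $|t-t'|/\sqrt K$. Fix a small $\eta>0$. By (\ref{unweight}) it suffices to prove the bounds, with constants depending on $\eta$, outside a set of forms of measure $O_\vartheta(\eta)+o(1)$.

\subsection{The upper bounds}
Let $N=2^i\sqrt K\le K$ with $i\ge0$. Let $I_N$ be the $t$-interval corresponding to $x\in[N,2N]$, and let $\mathcal N_g(N)$ count the zeroes $z_t$ with $t\in I_N$. Define
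\[
R(t):=1+\sqrt K\,\mathrm{dist}\big(z_t,\{z:|G(z)|^2\ge\eta H\}\big).
\]
This function is $1$-Lipschitz. The points used in $\mathcal M_g(x;L,L)$ lie within distance $O(L/\sqrt K)$ of $z_t$. So there is an absolute $C_0\ge1$ such that
\begin{equation}\label{hole}
R(t)>C_0L\quad\Longrightarrow\quad\mathcal M_g(x;L,L)<\eta.
\end{equation}

If $R>2C_0\sqrt K$ somewhere on $I_N$, then (\ref{hole}) applies on all of $I_N$ with $L=\sqrt K/10$. By Lemma \ref{mass}, the forms in $\mathcal G_\eta$ for which this happens have measure $O(K^{-1/3})$. Discard them for each of the $O(\log K)$ values of $N$, and call the remaining set $\mathcal G$. For $g\in\mathcal G$ we have $R\ll\sqrt K$ on every $I_N$.

Let $n(t)$ be the number of zeroes $z_{t_0}$ with $|t_0-t|\le R(t)$. Suppose that $t_0\in I_N$ gives a zero and $|t-t_0|\le R(t_0)/2$. Then this zero is counted by $n(t)$, and $R(t)\asymp R(t_0)$. Such $t$ fill a subset of $I_N$ of length $\gg R(t_0)$. Hence
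\begin{equation}\label{cover}
\mathcal N_g(N)\ll\int_{I_N}\frac{n(t)}{R(t)}\,\mathrm dt.
\end{equation}

The mean of $\log y$ over the circle of radius $\rho$ about $w$ is $\log\Im(w)-2\log\cosh(\rho/2)$. Jensen's formula therefore reads
\[
\sum_{\substack{g(\zeta)=0\\ \mathrm{dist}(\zeta,w)<\rho}}\log\frac{\tanh(\rho/2)}{\tanh(\mathrm{dist}(\zeta,w)/2)}=s\log\cosh\frac\rho2+\underset{\mathrm{dist}(z,w)=\rho}{\mathrm{mean}}\ \log\frac{|G(z)|}{|G(w)|}.
\]
Choose $w$ within distance $R/\sqrt K$ of $z_t$ with $|G(w)|^2\ge\eta H$. Near $z_t$, translation by $1$ moves points by $O(H/\sqrt K)$. So every zero counted by $n(t)$ has $\gg1+R/H$ integer translates within distance $\rho_0=C_1R/\sqrt K$ of $w$, for a suitable absolute $C_1$. Averaging Jensen's formula over $2\rho_0\le\rho\le3\rho_0$ gives
\[
\left(1+\frac RH\right)n(t)\ll R^2+\mathcal U(t,4C_1R).
\]
Here $\mathcal U(t,L)$ is the mean of $\log^+(|G|^2/H)$ over the disc of radius $L/\sqrt K$ about $z_t$. With $L$ running over powers of two, it follows that
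\begin{equation}\label{local}
\frac{n(t)}{R(t)}\ll1+\sum_{L\le\sqrt K/10}\min(L,H)1_{R(t)>C_0L}+\sum_{L\ll\sqrt K}\frac{\mathcal U(t,L)}L.
\end{equation}

By (\ref{hole}) and Lemma \ref{mass}, the first sum, restricted to $g\in\mathcal G$, has $\E_N$-mean
\[
\ll\sum_L\min(L,H)\left(\frac{\log K}{(HL)^{3/4}}+\frac1{L^2}+\frac{K^\eps}L\sqrt{\frac NK}\right)\ll\frac{\log K}{\sqrt H}+1+K^\eps\sqrt{\frac NK}.
\]
We always have $\mathcal U\ll\log K$, since $|c_g(n)|\le Kn$. If $N\le K^{1-\vartheta}$, then $\log^+u\le u$ together with (\ref{pet}) and (\ref{W}) gives $\E[\mathcal U]\ll1$. Thus (\ref{cover}) and (\ref{local}) yield
\[
\E[1_{\mathcal G}\,\mathcal N_g(N)]\ll\begin{cases}\sqrt K\,(1+H^{-1/2}\log K)&\text{if }N\le K^{1-\vartheta},\\K^{1/2+\eps}&\text{if }N\le K.\end{cases}
\]
Since $H=2^i$, the sums over $N$ are $O(\sqrt K\log K)$ and $O(K^{1/2+\eps})$, respectively. These two ranges of $N$ cover all points of $\delta_j$ with $x\ge\sqrt K$ in $\mathcal F_{K^\vartheta}$ and in $\mathcal F_1$, respectively. Markov's inequality now gives both upper bounds for the zeroes below height $y_0=s/(4\pi\sqrt K)$.

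It remains to count the zeroes above $y_0$. Let $g\in\mathcal G$. The case $N=\sqrt K$ provides a point $w$ with $\Im(w)\asymp\sqrt K$ and $|G(w)|^2\ge\eta$. Put $y_1=\frac12\min(y_0,\Im(w))$ and view $g$ as a function of $e(z-iy_1)$ in the unit disc. There it is bounded by $e^{O(K)}|g(w)|$. The Blaschke factor of each zero above $y_0$ has modulus at most $3e^{-2\pi y_1}$ at $w$. So there are $O(K/y_1)=O(\sqrt K)$ such zeroes.

\subsection{The lower bound}
Let $\mathcal I$ be the $t$-interval corresponding to $K^{1/2+\vartheta/3}\le x\le K^{1/2+2\vartheta/3}$. It has length $\asymp\sqrt K\log K$, and its points lie above height $K^{1/2-\vartheta}$. Write $\langle\cdot\rangle$ for the mean over $\mathcal I$. Put
\[
S(t):=(\sqrt K/x)^{1/2}G(\alpha_0,x)\in\mathbb R,\qquad S_B(t):=\frac1B\int_t^{t+B}S(u)\,\mathrm du,
\]
where $B\ge1$ is a constant to be chosen.

Lemma \ref{L4} gives $\E[\langle S^4\rangle]\ll1$. By (\ref{W}), the coefficient of $c_g(n)$ in $S_B(t)$ is $\ll H^{-1/2}B^{-1}e^{-c'|n-x|/(HB)}$ for some $c'>0$. So (\ref{pet}) gives $\E[\langle S_B^2\rangle]\ll1/B$.

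Next apply Lemma \ref{mass} with $L=K^{1/4}$ and $L'=0$. For all $g\in\mathcal G_\eta$ outside a set of measure $o(1)$, we have $\mathcal M_g(x;L,0)\ge\eta$ on at least half of $\mathcal I$. Also $\mathcal M_g(x;L,0)\ll L^{-1}\int_t^{t+L}S^2$. Hence, outside a set of forms of measure $O_\vartheta(\eta)+o(1)$,
\[
\langle S^2\rangle\gg\eta,\qquad\langle S^4\rangle\le\frac1\eta,\qquad\langle S_B^2\rangle\le\frac1{\eta B}.
\]
For these forms H\"older's inequality gives $\langle|S|\rangle\ge\langle S^2\rangle^{3/2}\langle S^4\rangle^{-1/2}\gg\eta^2$, with an absolute implied constant.

Let $\mathcal J$ be the set of $t$ such that $[t,t+B]\subset\mathcal I$ contains a sign change of $S$. On an interval $[t,t+B]$ without a sign change, the mean of $|S|$ equals $|S_B(t)|$. Using H\"older's inequality on $\mathcal J$ and near the ends of $\mathcal I$, we get
\[
\langle|S|\rangle\le(\eta B)^{-1/2}+\eta^{-1/4}\langle1_{\mathcal J}\rangle^{3/4}+o(1).
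\]
Take $B$ to be a large multiple of $\eta^{-5}$. Then $\mathcal J$ has length $\gg\sqrt K\log K$. Each sign change accounts for length at most $B$, so $g$ has $\gg\sqrt K\log K$ distinct zeroes on $\delta_j$ above height $K^{1/2-\vartheta}$. \qed

\section{Proof of Theorem \ref{half}}

\noindent The following lemma applies to every form.

\begin{lemma}\label{descartes}
Let $g\in\mathcal S_K$ with $K$ large. Suppose that $n_0\le1.01\,s/(4\pi\sqrt{K\log K})$ and $|c_g(n_0)|\ge1/K$. Let $\nu$ be the order of $g$ at $\infty$, and put $Y_0=s/(4\pi n_0)$. Then
\[
Z(g,Y_0)=n_0-\nu\qquad\text{and}\qquad Z_1(g,Y_0)+Z_2(g,Y_0)\le\frac{n_0-\nu}2+1.
\]
\end{lemma}

\begin{proof}
Write $g=\sum a_nq^n$ with $q=e(z)$, and put $r=e^{-2\pi Y_0}$. We have $t-1-\log t\ge\frac14\min((t-1)^2,|t-1|)$ and $s/n_0^2\ge72\log K$. Hence $W_s(n/n_0)\le K^{-9|n-n_0|}$. With $|c_g(n)|\le Kn$ this gives
\begin{equation}\label{dom}
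\sum_{n\ne n_0}K^{|n-n_0|}|a_n|r^n<|a_{n_0}|r^{n_0}.
\end{equation}
The first assertion follows from Rouch\'e's theorem.

For the second we adapt the usual proof of Descartes' rule of signs. Suppose that $a_1,\dots,a_{n_0}$ has $v$ sign changes. Let $l_1<\dots<l_v<n_0$ be the indices of the last non-zero terms before these changes. Apply $\prod_i(q\frac{\mathrm d}{\mathrm dq}-l_i)$ to $g$. The resulting non-zero coefficients with $n\le n_0$ all have the same sign. For $n>n_0$,
\[
\prod_i\frac{n-l_i}{n_0-l_i}\le\binom n{n_0}\le(n_0+1)^{n-n_0}\le K^{n-n_0}.
\]
By (\ref{dom}) the new function has no zero in $0<q\le r$. By Rolle's theorem $g$ has at most $v$ zeroes there. In the same way, the number of zeroes in $-r\le q<0$ is at most the number $v'$ of sign changes of $(-1)^na_n$, $n\le n_0$. These two intervals correspond to $\delta_2$ and $\delta_1$.

Let $n<n'$ be consecutive indices of non-zero coefficients. If $n'-n$ is odd, they contribute exactly $1$ to $v+v'$. If $n'-n$ is even, they contribute at most $2$, and admissibility forces $4\mid n'-n$. In both cases the contribution is at most the number of admissible integers in $(n,n']$. Summing over $(\nu,n_0]$ gives the claim.
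\end{proof}

Apply Proposition \ref{diag} with $M=N/\log K$ to each power of two $N\in[K^{\vartheta/2},\sqrt K]$. Outside a set of forms of measure $o(1)$ we have $\mathfrak m_g-\mathfrak e_g\ge2/\log K$. By Chebyshev's inequality we may discard a further set of measure $o(1)$ so that the following holds for every such $N$: the set of $x\in[N,2N]$ with $\Lambda_g(x,M)<1/\log K$ has length $o(N/\log K)$. By (\ref{unweight}) we have discarded $o(K^2)$ forms.

For each remaining form, every interval $[X,X(1+3/\log K)]$ with $2K^{\vartheta/2}\le X\le\sqrt K/2$ contains an $n$ with $|c_g(n)|\ge1/K$. In particular $\nu\ll K^{\vartheta/2}=o(k/Y)$. There are also such integers $n_0\le s/(4\pi Y)\le n_1$ with $n_0\sim n_1$. The counting functions are monotone in $Y$, so Lemma \ref{descartes} at $n_0$ and $n_1$ gives
\[
n_0-\nu\le Z(g,Y)\le n_1\qquad\text{and}\qquad Z_1(g,Y)+Z_2(g,Y)\le\frac{n_1}2+1.
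\]
This proves the theorem. \qed

\end{document}
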